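\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}

\title[Neck Pinches of Lagrangian Mean Curvature Flows]{On the Structure of Neck Pinches of Lagrangian Mean Curvature Flows in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Lagrangian mean curvature flows that pinch a Lawlor neck in a Calabi--Yau manifold of complex dimension $n \ge 3$.
We prove that such neck pinches occur for an open set of closed initial Lagrangians and that the flow continues through them, as conjectured by Joyce.
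With no symmetry assumption, we also classify the rates when a neck pinch is the only singularity of a closed flow.
The size of the neck is asymptotic to a multiple of either $(T-t)^{1/2}|\log(T-t)|^{-1/(n-2)}$ or $(T-t)^{K/2}$ for an integer $K \ge 2$.
The first behavior is stable and has unbounded mean curvature. In the other cases the mean curvature stays bounded.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X, \omega, J, \Omega)$ be a Calabi--Yau manifold of complex dimension $n$.
A Lagrangian $L$ in $X$ is graded if $\Omega|_L = e^{i\theta} dV_L$ for a real function $\theta$, called its phase.
Mean curvature flow preserves graded Lagrangians and takes the form
$$\partial_t F = H = J \nabla \theta, \qquad (\partial_t - \Delta)\theta = 0.$$
Thomas--Yau \cite{TY02} proposed this flow as a way to find special Lagrangians, and Neves \cite{Nev07, Nev13} showed that it forms singularities in finite time.

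Joyce \cite[\S 3.5]{Joy15} conjectured that, in every dimension, a compact flow can become singular by pinching a Lawlor neck, that it then continues as an immersed flow with a new double point, and that this behavior survives small perturbations of the initial data.
For $n = 2$, Lotay--Schulze--Sz\'ekelyhidi \cite{LSS22} continued the flow through such singularities, and Sz\'ekelyhidi \cite{Sze26} found stable examples in compact Calabi--Yau surfaces.
This article treats all dimensions $n \ge 3$.

Informally, a flow has a \emph{neck pinch} at $(x_0, T)$ if $\lambda(t)^{-1}(L_t - \xi(t))$ converges to a Lawlor neck $N$ of unit size for some $\xi(t) \to x_0$ and $\lambda(t) \to 0$, and the rest of $L_t$ near $x_0$ consists of two almost flat sheets (Definition \ref{defn pinch}).
We call the neck pinch \emph{nondegenerate} if
\begin{equation} \label{log law}
\lambda(t)^2 = (1 + o(1))\,(T-t) \left( \frac{2 (4\pi)^{n/2}}{n(n-2)\, \kappa(N)\, |\log(T-t)|} \right)^{\frac{2}{n-2}},
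\end{equation}
where $\kappa(N) > 0$ is the explicit constant in \eqref{kappa}.
A \emph{Lawlor double point} is a transverse double point at which the two sheets have equal phase and the characteristic angles sum to $\pi$.
Our first result is the geometric content of Joyce's conjecture.

\begin{thm} \label{main 1}
Let $n \ge 3$ and let $\hat L$ be a closed, graded, immersed Lagrangian in $X$ with a Lawlor double point.
A surgery in an arbitrarily small neighborhood of this point produces a closed graded Lagrangian with the following property: at its first singular time $T < \infty$, its flow has exactly one singular point, and that point is a nondegenerate neck pinch.

This property is open among closed graded Lagrangian immersions in the $C^\infty$ topology.
Every flow with the property converges at time $T$ to a $C^1$ immersed Lagrangian with a Lawlor double point, and continues from it as a smooth immersed graded flow.
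\end{thm}

For example, $\hat L$ may be the union of two special Lagrangian tori that meet once in a flat torus.
Next, we determine the other ways in which a neck can pinch. This result is local.

\begin{thm} \label{main 2}
Let $n \ge 3$ and suppose a graded Lagrangian mean curvature flow has a neck pinch at $(x_0, T)$. Then exactly one of the following holds as $t \nearrow T$:
\begin{enumerate}
\item[(a)] the neck pinch is nondegenerate;
\item[(b)] $\lambda(t)^2 = (c + o(1))(T-t)^K$ for some $c > 0$ and some integer $K \ge 2$;
\item[(c)] $\lambda(t) = O((T-t)^j)$ for every $j$.
\end{enumerate}
Near $(x_0,T)$, the mean curvature is unbounded in case (a) and bounded in case (b).
\end{thm}

A global argument removes the last case.

\begin{thm} \label{main 3}
In Theorem \ref{main 2}, assume that the flow is closed and smooth for $t<T$, and that $x_0$ is its only singular point at time $T$. Then case (c) does not occur.
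\end{thm}

We recall what was known for $n \ge 3$.
Wood \cite{Woo24} identified Lawlor necks as the blow-ups of equivariant flows.
Under suitable hypotheses, Li--Sz\'ekelyhidi \cite{LS24} found a Lawlor neck along one blow-up sequence when a tangent flow is a transverse pair of planes.
Su--Tsai--Wood \cite{STW24} constructed necks that pinch in infinite time.
Stolarski--Su constructed flows in $\C^n$ whose curvature grows like $(T-t)^{-K/2}$, as in case (b) \cite{SS26a}, and proved that these have bounded mean curvature for $K \ge 3$ \cite{SS26b}.
Ghosh \cite{Gho26} has announced work on Lawlor neck pinching by different methods.
The exponent in \eqref{log law} also appears in the melting of ice balls \cite{HV97}.

Our starting point is the principle behind Stolarski's study of flows with bounded mean curvature \cite{Sto23}.
If the speed is small relative to the scale, then blow-ups are static, and elliptic theory applied to single time-slices identifies them.
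In \cite[\S 4]{Sto23}, which builds on \cite[\S 8]{LSS22}, this produces a Hardt--Simon surface along one sequence of times.
Here $H$ is unbounded in the main case, and small oscillation of $\theta$ replaces the bound on $H$.
We apply the principle to \emph{every} time-slice, with the uniqueness theorem of Imagi--Joyce--Oliveira dos Santos \cite{IJS16} as the elliptic input.
Seen from the two sheets, the neck then acts as a point source of known strength and sign.
The sign keeps the sheets from drifting, and the strength gives \eqref{log law}.
No spectral analysis on the neck is needed.

We do not address the Floer-theoretic data in Joyce's conjecture, nor whether degenerate neck pinches can be perturbed away.
We also do not prove that every singularity with a two-plane tangent flow is a neck pinch in our sense.
Theorem \ref{thm persistence} gives a sufficient condition that involves one time-slice.

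Section \ref{sect prelim} fixes notation and shows that small necks are almost static.
Section \ref{sect comparison} compares the flow with immersed flows that have no neck.
Theorems \ref{main 2}, \ref{main 1} and \ref{main 3} are proved in Sections \ref{sect rates}, \ref{sect stable} and \ref{sect finite order}, respectively.
Appendix \ref{appendix} contains a lemma in one complex variable used in Section \ref{sect finite order}.

\section{Preliminaries} \label{sect prelim}

Throughout, $n \ge 3$ and $m = n - \frac1{10}$.
A \emph{flow} is a smooth, proper, graded Lagrangian mean curvature flow.
The symbol $\Psi$ denotes a positive function of $\epsilon$ that tends to $0$ with $\epsilon$ and may change from line to line.
All statements are made for sufficiently small $\epsilon$.

\subsection{Charts and Potentials}

A \emph{chart} is a Darboux chart $B_2 \subset \C^n$ for a constant multiple of $\omega$, with time rescaled accordingly.
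We may multiply $\Omega$ by a constant, which shifts $\theta$.
The chart is \emph{$\epsilon$-flat} if $J$ and $\Omega$ are $\epsilon$-close to the standard structures in $C^{\lfloor 1/\epsilon \rfloor}(B_2)$.
We use pseudolocality in the following form \cite{Whi05, INS19}.
\begin{enumerate}
\item[(P)] Suppose a flow in a ball of radius $r$ in an $\epsilon$-flat chart is initially a graph of slope at most $\epsilon$. For $t \le \epsilon r^2$, in the concentric ball of radius $r/2$, it is a graph of slope at most $\Psi$ and satisfies $|\nabla^j A| \le C_j t^{-(j+1)/2}$.
\end{enumerate}

Let $\varpi = \frac12 \sum (x_j dy_j - y_j dx_j)$.
If the slices of a flow in a chart are simply connected, there are functions $\beta_t$ on $L_t$ with
\begin{equation} \label{beta}
d\beta_t = \varpi|_{L_t}, \qquad \tfrac{d}{dt} \beta_t(z(t)) = \varpi(\dot z) - \theta \quad \text{for every curve } z(t) \in L_t.
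\end{equation}
This follows from Cartan's formula and $\omega(H, \cdot)|_{L_t} = -d\theta$.
Suppose part of $L_t$ is a graph over a Lagrangian plane, which we identify with $\R^n$ by a unitary map.
Its \emph{potential} is $u = \frac12 x \cdot y - \beta$. The graph is then $y = Du(x)$, and $\partial_t u = \theta$.

Now let two smooth sheets, labelled $\pm$, move by the flow and meet transversally in one point.
Given $\beta_\pm$ as in \eqref{beta}, their \emph{action} $f$ and \emph{phase gap} $\delta$ are the values of $\beta_+ - \beta_-$ and $\theta_+ - \theta_-$ at that point.
The action is unchanged by translations of the chart and scales like area. By \eqref{beta},
\begin{equation} \label{action evol}
f' = -\delta.
\end{equation}

\subsection{Lawlor Necks}

For $a_1, \dots, a_n > 0$, set $P(s) = s^{-2}(\prod_j (1 + a_j s^2) - 1)$ and
$$\psi_j(s) = \int_{-\infty}^s \frac{a_j \, ds'}{(1 + a_j s'^2)\sqrt{P(s')}}, \qquad z_j(s) = e^{i\psi_j(s)} \sqrt{a_j^{-1} + s^2}.$$
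A \emph{Lawlor neck} \cite{Law89} is a unitary image of $\{ (z_1(s) x_1, \dots, z_n(s) x_n) : s \in \R,\ |x| = 1 \}$.
It is special Lagrangian and asymptotic to the planes $\Pi_- = \R^n$ and $\Pi_+ = \mathrm{diag}(e^{i\phi_j}) \R^n$, where $\phi_j = \psi_j(\infty)$ and $\sum \phi_j = \pi$.
From the first end to the second, $\beta$ increases by $\int_\R (2\sqrt P)^{-1} ds$.
We call the neck a \emph{unit neck} if this number is $1$.
Each such pair of planes determines one unit neck, which depends continuously on the pair; see \cite{IJS16}.

For a unit neck $N$, put
\begin{equation} \label{kappa}
\kappa(N) = \omega_n (a_1 \cdots a_n)^{-1/2},
\end{equation}
where $\omega_n$ is the volume of the unit $n$-ball.
As $s \to -\infty$ we have $\psi_j(s) \sim \kappa(N) |s|^{-n}/(n \omega_n)$, and $\phi_j - \psi_j(s)$ has the same asymptotics as $s \to \infty$.
The potentials of the two ends therefore satisfy, with derivatives,
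\begin{equation} \label{neck expansion}
u_\pm = q_\pm \pm \kappa(N)\, G_\pm + O(|x|^{1-n}).
\end{equation}
Here $q_\pm$ are quadratic polynomials that describe the asymptotic planes and have action $1$, and $G_\pm > 0$ are the Green functions of these planes.
The expansion also holds if the ends are written as graphs over nearby planes, because a change $w$ of potential always causes the normal displacement $J\nabla w$ to first order.

\begin{thm}[\cite{IJS16}] \label{thm IJS}
Let $L \subset \C^n$, $n \ge 3$, be a properly embedded exact special Lagrangian.
Suppose $L$ approaches a transverse pair of special Lagrangian planes at distance $O(|x|^{\rho - 1})$, with derivatives, for some $\rho < 0$.
Then $L$ is a Lawlor neck.
\end{thm}

From now on we fix a unit neck $N$ of phase $0$ with planes $\Pi_\pm$.
Constants depend on $N$ and are uniform for nearby unit necks.

\subsection{The Graphical Equation}

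In an $\epsilon$-flat chart, the phase of a graph over $\Pi_\pm$ is $\Theta(x, Du, D^2u)$, where $\Theta(x,y,M)$ is $O(\epsilon)$-close to $\tr \arctan M$.
Let $\chi$ be a cutoff that equals $1$ on $[0,1]$ and vanishes beyond $\frac43$. For small $\sigma > 0$, define
\begin{align*}
F_0(M) &= \tr M + \chi(|M|/\sigma)(\tr \arctan M - \tr M), \\
F(x,y,M) &= F_0(M) + \chi(|x|)\chi(|y|)\chi(|M|/\sigma)(\Theta(x,y,M) - \tr \arctan M),
\end{align*}
and write $F[v] = F(x, Dv, D^2 v)$.
Then $F = \Theta$ when $|x|, |y| \le 1$ and $|M| \le \sigma$.
The difference of two solutions of $\partial_t v = F[v]$ is annihilated by an operator
\begin{equation} \label{linear op}
\mathcal L = \partial_t - a^{ij}\partial_{ij} - b^i \partial_i, \qquad |a - I| \le C\sigma, \quad |b| \le C\epsilon.
\end{equation}

We fix $\sigma$ so small that the following three facts hold.
First, the Cauchy and Dirichlet problems are solvable in Sobolev spaces of exponent $n+3$, by a contraction argument based on the heat or Laplace operator.
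Second, the Cordes--Nirenberg and Schauder estimates apply to difference quotients.
Thus, if a solution differs from an affine function of $x$ by at most $\eta r^2$ on a backward parabolic ball $P_r$, with $r, \eta \le 1$, then
\begin{equation} \label{interior}
|\partial_t^i D^j v| \le C_{ij} (\eta + \epsilon) r^{2 - 2i - j} \quad \text{on } P_{r/2} \qquad (2i + j \ge 2).
\end{equation}
For orders not controlled by $\epsilon$-flatness, the constants may depend on the chart.
Third, for a fixed $\gamma_0 \in (1, n/m)$,
\begin{equation} \label{barrier}
\Phi(x,t) = t^{-m/2} e^{-|x|^2/(4\gamma_0 t)} \quad \text{satisfies} \quad \mathcal L \Phi \ge 0 \quad \text{for } 0 < t \le 2.
\end{equation}
Indeed, $(\partial_t - \Delta)\Phi \ge c(t^{-1} + |x|^2t^{-2})\Phi \ge c(|D^2\Phi| + |D\Phi|)$.
When $b = 0$, \eqref{barrier} holds for all $t>0$, and $(1 + |x|^2)^{1 - m/2}$ is a strict supersolution.

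\subsection{Necks in Time-Slices}

\begin{definition} \label{defn neck}
A properly embedded Lagrangian $L \subset B_r$, $\frac12 \le r \le 1$, has an \emph{$\epsilon$-neck} in $B_r$ with center $\xi$ and size $\lambda$ if $|\xi| + \lambda/\epsilon \le \epsilon$ and
\begin{enumerate}
\item[(i)] in $B_{2/\epsilon}$, $\lambda^{-1}(L - \xi)$ is a normal graph over $N$ of $C^1$ norm at most $\epsilon$;
\item[(ii)] outside $B_{\lambda/\epsilon}(\xi)$, $L$ is the union of two graphs over domains in $\Pi_\pm$, and $|D^2 u_\pm| \le \epsilon$.
\end{enumerate}
\end{definition}

Such an $L$ is simply connected, so both potentials come from one function $\beta$.
In an $\epsilon$-flat chart we normalize its grading so that $|\theta| \le C\epsilon$.

\begin{definition} \label{defn pinch}
Fix a chart centered at $x_0$ in which $J$ is standard at the origin.
A flow defined for $t<T$ has a \emph{neck pinch} at $(x_0, T)$, modelled on $N$, if there are $\xi(t) \to 0$ and $\lambda(t) \to 0$ with the following property.
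For every $\epsilon > 0$ and every sufficiently small $r > 0$, $r^{-1}L_t$ has an $\epsilon$-neck in $B_1$ with center $\xi(t)/r$ and size $\lambda(t)/r$ once $t$ is close enough to $T$.
\end{definition}

We fix $\epsilon_0 > 0$ much smaller than $\sigma$, and always take $\epsilon \ll \epsilon_0$.
Constants called $C_0$ are independent of $\epsilon_0$; all others may depend on it.

\begin{lem}[Small necks are almost static] \label{lem static}
Let $(L_t)_{t \in [t_0,T)}$ be a flow in an $\epsilon$-flat chart with $|\theta| \le \epsilon$.
Suppose every slice has an $\epsilon_0$-neck of size at most $\sqrt\epsilon$, and that the initial size is at most $\frac12\sqrt{T - t_0}$.
Then there are piecewise constant $\xi(t)$, $\lambda(t)$ and unit necks $N_t$, whose planes are $C_0\epsilon_0$-close to $\Pi_\pm$, such that
$$\lambda(t)^{-1}(L_s - \xi(t)) \text{ is $\Psi$-close to $N_t$ on } B_{1/\Psi} \quad \text{for } t \le s \le t + \lambda(t)^2/\Psi.$$
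The closeness holds in Hausdorff distance, and smoothly if $s \ge t_0 + 2\lambda(t_0)^2$.
\end{lem}

\begin{proof}
Let $\lambda_j$ be the given size at time $t_j$, and put $t_{j+1} = t_j + \lambda_j^2$.
Take a sequence of flows with $\epsilon \to 0$ and indices with $t_{j+1} < T$.
Rescale by $\lambda_j^{-1}$ about the given center at time $t_j$.
By (P), a subsequence converges smoothly on a time interval $(0,c]$, and the limit attains its initial data in Hausdorff distance.
The limit has $\theta = 0$, so it is a static special Lagrangian $N'$ satisfying (i) and (ii) with $\epsilon_0$.
Repeated use of (P) extends the convergence to all positive times at which the flows are defined.

We find the asymptotics of $N'$ as in \cite{CL03}.
Extend the potential $u$ of an end to $\R^n$, and solve $F_0(D^2 v) = 0$ in $B_R$ with $v = u$ on $\partial B_R$.
The stationary barrier gives $|u - v| \le C(1 + |x|)^{2-m}$, uniformly in $R$.
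As $R \to \infty$ we obtain an entire solution of quadratic growth, which is a quadratic polynomial by \eqref{interior}.
Theorem \ref{thm IJS}, with $\rho = 2-m$, shows that $N'$ is a translated Lawlor neck.
If $\epsilon_0$ is small, its center is near $0$ and its size is near $1$.

Use the center, size and shape found at time $t_j$ on the interval $[t_{j+1}, t_{j+2})$, and those found at time $t_0$ also on $[t_0,t_1)$.
\end{proof}

From now on $\xi(t)$ and $\lambda(t)$ denote these functions, and $\xi_\pm(t)$ are the projections of $\xi(t)$ to $\Pi_\pm$.

\begin{lem}[Filling in the sheets] \label{lem fill}
In the setting of Lemma \ref{lem static}, there are smooth functions $\hat u_\pm$, defined across the neck, that equal $u_\pm$ where $|x - \xi_\pm(t)| \ge 10\lambda(t)/\epsilon_0$ and satisfy $|D^2 \hat u_\pm| + |\partial_t \hat u_\pm| \le C_0 \epsilon_0$. Moreover,
\begin{equation} \label{slow}
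|\lambda(t)^2 - \lambda(s)^2| \le \Psi\,(\lambda(t)^2 + |t-s|), \qquad |\xi(t) - \xi(s)| \le C(\l(t) + \sqrt{|t-s|}),
\end{equation}
where $\l(t)=\lambda(t)$.
\end{lem}

\begin{proof}
Over a time $\lambda^2$, the quantity $\lambda^2$ changes by at most $\Psi\lambda^2$. This gives the first inequality.

Cover the time interval, with bounded overlap, by intervals $I_j \ni s_j$ of length $\rho_j^2$, where $\rho_j = \lambda(s_j)/\epsilon_0$.
On $\{3\rho_j \le |x - \xi_\pm(s_j)| \le 9\rho_j\} \times I_j$ we have $|D^2 u_\pm| \le \epsilon_0$ and $|\partial_t u_\pm| \le \epsilon$.
So $u_\pm$ is within $C_0\epsilon_0\rho_j^2$ of an affine function of $x$ there.
Interpolate to this function with a cutoff in $x$, and patch with a partition of unity in $t$.

The resulting bounds imply $|D\hat u_\pm(x,t) - D\hat u_\pm(x,s)| \le C\sqrt{|t-s|}$.
The two filled-in graphs are uniformly transverse and meet within $C\lambda(t)$ of $\xi(t)$. This gives the second inequality.
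\end{proof}

\section{Comparison with Immersed Flows} \label{sect comparison}

\begin{assumption} \label{assumption}
$(L_t)_{t \in [-2,0)}$ is a flow in an $\epsilon$-flat chart, every slice has an $\epsilon_0$-neck in $B_1$, and $|\theta| + |u_\pm| + |\xi|^2 + \lambda^2 \le \epsilon$.
\end{assumption}

This assumption is in force throughout the section.
If $\lambda$ is bounded below, the flow extends smoothly to $t = 0$ in $B_{3/4}$.
Otherwise \eqref{slow} shows that $\lambda(t)^2 \le \Psi|t|$ and that $\xi(t)$ has a limit $\xi(0)$. This is then the only singular point, and we set $\lambda(0) = 0$.
We write
$$\Lambda(s) = \sup_{[s,0]} \lambda, \qquad d(x,t) = \lambda(t) + |x - \xi_\pm(t)|,$$
and usually omit the subscript $\pm$.

\subsection{Switching Off the Neck}

Multiply $\hat u$ by a cutoff that equals $1$ on $B_{1/2}$ and is supported in $B_{3/4}$.
Then, on $\R^n \times [-1,0]$,
$$\partial_t \hat u = F[\hat u] + g + h.$$
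Here $|g| \le C$ and $g$ is supported in $\{|x - \xi_\pm(t)| \le C\lambda(t)\}$.
The function $h$ is supported in $\{\frac12 \le |x| \le 2\}$ and is $O(\epsilon)$ with its derivatives.

For $s \in [-\frac14, 0]$, let $v^s$ equal $\hat u$ for $t \le s$ and solve $\partial_t v = F[v] + h$ for $t \ge s$. In particular, $v^0 = \hat u$.

\begin{lem} \label{lem decay}
Let $-\frac14 \le s \le s' \le 0$, $\Lambda = \Lambda(s)$, and $w = v^{s'} - v^s$.
Put $\varrho = \min\{1, ((t-s')_+ + d^2)^{1/2}\}$.
Then $|w| \le C\Lambda^2$.
There is $C_1$ such that, where $t \ge s$ and $\varrho \ge C_1\Lambda$,
\begin{equation} \label{decay}
|\partial_t^i D^j w| \le C_{ij}\Lambda^m \varrho^{2-m-2i-j} \qquad (i,j \ge 0).
\end{equation}
At these points $|D^2 v^s| \le \sigma$, and $|\partial_t^i D^j v^s| \le C_{ij}\varrho^{2-2i-j}$ for $2i + j \ge 2$.
\end{lem}

\begin{proof}
We have $\mathcal L w = g\mathbf 1_{(s,s')}$ with $\mathcal L$ as in \eqref{linear op}.
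Note that $|g| \le C\lambda(t)^m\Phi(x - \xi_\pm(t), \lambda(t)^2)$.
By \eqref{barrier} and the maximum principle,
$$|w(x,t)| \le C\int_s^{\min(s',t)} \lambda(\tau)^m\, \Phi\big(x - \xi_\pm(\tau),\, t - \tau + \lambda(\tau)^2\big)\, d\tau.$$
The integrand is at most $C\min\{1, \Lambda^m(t-\tau)^{-m/2}\}$ and $m > 2$, so $|w| \le C\Lambda^2$.
By \eqref{slow}, the integrand is also at most $C\Lambda^m(t - \tau + d(x,t)^2)^{-m/2}$.
This proves \eqref{decay} for $i = j = 0$.

If $\varrho \ge C_1\Lambda$, then $P_{c\varrho}(x,t)$ misses the support of $g\mathbf 1_{\{t<s'\}}$, again by \eqref{slow}.
On this ball, $v^s$ and $v^{s'}$ are within $C\Lambda^2$ of $\hat u$, so \eqref{interior} applies to them.
The Schauder estimates for $\mathcal L w = 0$ complete the proof.
\end{proof}

For $t - s \ge C_1^2\Lambda(s)^2$, the graphs of $Dv^s_\pm$ over $B_{1/2}$ therefore form a smooth immersed flow.
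Interpolation gives $|D(\hat u - v^s)| \le C\Lambda(s)$, so its double point lies within $C\Lambda(s)$ of $\xi(t)$.
Let $f_s(t)$ be its action.
The action depends smoothly on the two sheets, so \eqref{decay} and scaling give
\begin{equation} \label{action diff}
|\partial_t^i (f_{s'} - f_s)| \le C_i \Lambda(s)^m (t-s')^{1 - m/2 - i} \quad \text{if } t - s' \ge C_1^2\Lambda(s)^2.
\end{equation}

\begin{lem}[The action measures the neck] \label{lem action}
For each $\eta > 0$ there is $c > 0$ with the following property.
If $\epsilon \le c$, $\Lambda \ge \Lambda(s)$ and $\Lambda^2 \le c(t-s)$, then
$$|\lambda(t)^2 - f_s(t)| \le \eta\Lambda^2.$$
\end{lem}

\begin{proof}
Consider a sequence with $\epsilon \to 0$ and $\Lambda^2/(t-s) \to 0$. Rescale the slice at time $t$ by $\Lambda^{-1}$ about $\xi(t)$.
Along a subsequence, $\lambda(t)/\Lambda \to \lambda_\infty \in [0,1]$.
By Lemma \ref{lem decay}, $v^s_\pm$ converge to quadratic polynomials $q_\pm$, and $\hat u_\pm$ converge to functions $u^\infty_\pm$ with $u_\pm^\infty - q_\pm = O(|x|^{2-m})$.

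If $\lambda_\infty > 0$, the slices converge to a Lawlor neck of size $\lambda_\infty$ by Lemma \ref{lem static}.
Then $q_\pm$ are its asymptotic polynomials, and their action is $\lambda_\infty^2$.

If $\lambda_\infty = 0$, then $u^\infty_\pm \in C^{1,1}$ solve $F_0(D^2u) = 0$ away from the origin.
The maximum principle gives $u_\pm^\infty = q_\pm$.
Both limit graphs pass through the origin with the same value of $\beta$, since $\beta$ oscillates by at most $C\lambda(t)^2$ on the neck.
So the action is $0$.
\end{proof}

\subsection{The Effect of the Neck on the Sheets}

For $k \ge 1$ put $r_k = 2^{-k}$ and $s_k = -r_k^2$, and abbreviate $v^k = v^{s_k}$ and $f_k = f_{s_k}$.
Let $x^k_\pm$ be the projections of the double point of $v^k$ at time $0$. Define
\begin{gather*}
\delta_k = -f_k'(0), \qquad M^k_\pm = D^2v^k_\pm(x^k_\pm, 0), \\
\alpha_k = \frac{\Lambda(s_k)^2}{r_k^2}, \qquad E_k = \epsilon 2^{-k} + \sum_{j<k} 2^{j-k}\alpha_j^{m/2}.
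\end{gather*}
Note that $\alpha_{k+1} \le 4\alpha_k$.
Since $|v^1| \le C\epsilon$, all derivatives of $v^1$ are $O(\epsilon)$ for $t \ge s_2$.
As long as the $\alpha_j$ with $j \le k$ are small, summing \eqref{decay} gives, for $t \ge s_{k+1}$ and all $x$,
\begin{equation} \label{excess}
|\partial_t^i D^j v^k| \le C_{ij} E_k r_k^{2-2i-j} \quad (2i + j \ge 3), \qquad |f_k''| \le CE_k r_k^{-2}.
\end{equation}

\begin{lem} \label{lem response}
For each $\eta > 0$ there is $\alpha_* > 0$ with the following property.
Suppose $k \ge 2$, $\epsilon \le \alpha_*$, and $\alpha_j \le \alpha_*$ for $j < k$. Then
\begin{align}
\big|\lambda(t)^2 - f_{k-1}(0) - \delta_{k-1}|t|\big| &\le (\eta\alpha_{k-1} + CE_k)r_k^2 \quad \text{on } [s_k, 0], \label{affine} \\
|M^{k+1}_\pm - M^k_\pm| &\le C(\alpha_{k-1} + E_k)^{n/2}, \label{drift} \\
|\delta_{k+1} - \delta_k + I_k| &\le \eta(\alpha_{k-1} + E_k)^{n/2}, \label{gap}
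\end{align}
where
$$I_k = \frac{n}{(4\pi)^{n/2}} \int_{s_k}^{s_{k+1}} \kappa(N_t)\, \lambda(t)^n\, |t|^{-\frac n2 - 1}\, dt.$$
\end{lem}

\begin{proof}
Estimate \eqref{affine} follows from Lemma \ref{lem action} and \eqref{excess}.

For the rest, rescale so that $r_k = 1$, and put $\Lambda = \Lambda(s_{k-1})$, so that $\Lambda^2 = 4\alpha_{k-1}$.
Below, $o(1)$ denotes quantities that tend to $0$ with $\alpha_*$.
The function $w = v^{k+1} - v^k$ vanishes for $t \le -1$ and equals $\hat u - v^k$ for $-1 \le t \le -\frac14$.
Let $a_0 = \partial_M F$, evaluated at the jet of $v^k$ at $(x^k, 0)$.
The operator $\partial_t - a_0^{ij}\partial_{ij}$ is the heat operator of the tangent plane at that point.
Let $\Gamma$ be its heat kernel, integrate with respect to the volume of that plane, and set
$$\mu = (\partial_t - a_0^{ij}\partial_{ij})w.$$

\emph{Step 1: size of $\mu$.}
Let $\varrho^2 = \min\{1, (t + \frac14)_+ + d^2\}$.
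Compare $v^k$ and $v^{k+1}$ with $v^{k-1}$ by \eqref{decay}, and apply \eqref{excess} to $v^{k-1}$.
Where $\varrho \ge C_1\Lambda$, this bounds the coefficients of the equation for $w$ by
$$|a - a_0| + |b| \le C(\Lambda/\varrho)^m + CE_k(1 + |x - x^k|).$$
Hence, at these points,
\begin{equation} \label{mu}
|\mu| \le C(\Lambda/\varrho)^{2m} + CE_k(1 + |x - x^k|)(\Lambda/\varrho)^m.
\end{equation}
For $t \ge -\frac18$ the same bound holds for the derivatives of $\mu$.
Where $\varrho \le C_1\Lambda$, the bound $|w| \le C\Lambda^2$ and local Sobolev estimates show that $|\mu|$ has bounded averages on parabolic balls of radius $\Lambda$.

Fix a large number $R$.
Divide $[-1, -\frac14]$ into intervals $I$ of length comparable to $\Lambda$, and let $Q_I = B_{R\Lambda}(\xi_\pm(t_I)) \times I$ for some $t_I \in I$.
The double point of $v^{k-1}$ moves with speed at most $CE_k$.
Hence $|\xi(t) - \xi(t_I)| \le C\Lambda$ on $I$, and $|x - x^k| = o(1)$ on $Q_I$.
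Since $m < n < 2m - 2$, we obtain
\begin{equation} \label{mass}
\int_{Q_I} |\mu| \le C(\Lambda^n + E_k\Lambda^m)|I|.
\end{equation}
Likewise, the part of $\mu$ outside the boxes $Q_I$ contributes at most
$$C\big(R^{n-2m}\Lambda^n + \Lambda^{n+1} + E_k\Lambda^m\big)$$
to the Duhamel formulas for $\partial_t w(x^k,0)$ and $D^2w(x^k, 0)$.

\emph{Step 2: flux.}
Let $I$ be any interval except the first.
By the divergence theorem, $\int_{Q_I}\mu$ equals the change of $\int w\,dx$ across $I$ minus the lateral flux of $w$.
The first term is $O(R^n\Lambda^{n+2}) = o(1)\Lambda^n|I|$.
For the second, the proof of Lemma \ref{lem action} applies at each $t \in I$.
It shows that, on the scale $\Lambda$ and away from the neck, $w$ is $C^1$-close to the function $u_\pm - q_\pm$ of a Lawlor neck of size $\lambda(t)$. This function is zero if the rescaled size tends to zero.
The planes of that neck are $o(1)$-close to the tangent planes at $(x^k_\pm, 0)$, by \eqref{decay} and \eqref{excess}.
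So \eqref{neck expansion} gives
$$\int_{Q_I}\mu_\pm = \pm\int_I \kappa(N_t)\lambda(t)^n\,dt + \big(O(R^{-1}) + o(1)\big)\Lambda^n|I|.$$

\emph{Step 3: conclusion.}
The double points of $v^k$ and $v^{k+1}$ at time $0$ differ by $O(\Lambda^m)$.
By \eqref{excess}, up to errors $O(E_k\Lambda^m)$, we have $M^{k+1} - M^k = D^2w(x^k,0)$ and
$$\delta_{k+1} - \delta_k = \partial_t w_+(x^k_+,0) - \partial_t w_-(x^k_-,0).$$
Since $1 + \frac m2 > \frac n2$, we have $E_k\Lambda^m = o(1)(\alpha_{k-1} + E_k)^{n/2}$.
Now \eqref{drift} follows from Step 1.
On $Q_I$ we have $\partial_t\Gamma(x^k - x, |t|) = -\frac n2 (4\pi)^{-n/2}|t|^{-n/2-1} + o(1)$.
Thus \eqref{gap} follows from \eqref{mass} and Step 2, if we first take $R$ large and then $\alpha_*$ small.
\end{proof}

The terms $I_k$ are positive and the phase gaps are small. This bounds the total rotation of the sheets.

\begin{prop} \label{prop improve}
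If $\lambda(0) > 0$, then $L_0$ has a $\Psi$-neck in $B_{1/2}$.
If $\lambda(0) = 0$, then $\sum_k \alpha_k^{n/2} \le \Psi$, $\delta_k \to 0$, and $M^k_\pm$ converge to limits of norm at most $\Psi$.
\end{prop}

\begin{proof}
Take $\eta$ small, $\alpha_*$ as in Lemma \ref{lem response}, and $\epsilon \ll \alpha_*$.
Let $k_* \le \infty$ be the first index with $\alpha_k > \alpha_*/16$.
For a finite $l \le k_*$, set $S = \sum_{k \le l}\alpha_k^{n/2}$.
After decreasing $\alpha_*$, Young's convolution inequality gives $\sum_{k \le l}E_k^{n/2} \le C\epsilon + \eta S$.

All norms on affine functions of $t$ are equivalent, so \eqref{affine} yields
$$|\delta_{k-1}| \le C(\alpha_{k-1} + E_k), \qquad \alpha_k^{n/2} \le C\big(I_k + \eta\alpha_{k-1}^{n/2} + E_k^{n/2}\big).$$
Summing the second inequality and using \eqref{gap}, we find
$$S \le C\big(|\delta_2| + |\delta_{l+1}| + \epsilon + \eta S\big) \le C\alpha_* + C\eta S.$$
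For small $\eta$ this gives $S \le C\alpha_*$.
By \eqref{drift}, $\sum_{k<l}|M^{k+1} - M^k| \le C\alpha_*$ and $|M^l| \le C\alpha_*$.

If $\lambda(0) = 0$, then $\alpha_k \le \Psi$ for all $k$, so $k_* = \infty$. The claims follow because $\alpha_*$ can be taken arbitrarily small.

If $\lambda(0) > 0$, then \eqref{slow} shows that $\lambda(0)$ is comparable to $\sqrt{\alpha_*}\,r_{k_*}$.
Where $d$ is comparable to $r_k$ with $k \le k_*$, \eqref{decay} and \eqref{excess} give, at time $0$,
\begin{equation} \label{hessian}
|D^2u - M^k| \le C\big(E_k + \alpha_k^{m/2}\big).
\end{equation}
Thus $|D^2u| \le C\alpha_*$ for $d \ge r_{k_*}$.
For $d \le r_{k_*}$, the slice is $\Psi$-close to the rescaled neck $N_0$ by Lemma \ref{lem static}.
Comparing the two descriptions at $d = r_{k_*}$ shows that the planes of $N_0$ are $C\alpha_*$-close to $\Pi_\pm$.
Since $\alpha_*$ is arbitrary, $L_0$ has a $\Psi$-neck.
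\end{proof}

\section{Rates of Neck Pinching} \label{sect rates}

\subsection{Persistence of Necks}

\begin{thm} \label{thm persistence}
Let $(L_t)_{t \in [0,T)}$, $T \le \epsilon$, be a flow in an $\epsilon$-flat chart.
Suppose $L_0$ has an $\epsilon$-neck in $B_1$ with center $\xi_0$ and size $\lambda_0$. Then:
\begin{enumerate}
\item every $L_t$ has a $\Psi$-neck in $B_{3/4}$;
\item if $t_1 \le T$, $\lambda_0^2 \le \epsilon t_1$ and $t_1/8 \le r^2 \le t_1/2$, then the flow dilated by $1/r$ about $(\xi_0, t_1)$ satisfies Assumption \ref{assumption} with $\Psi$ in place of $\epsilon$;
\item if the curvature in $B_{1/2}$ is unbounded, then there is exactly one singular point in $B_{1/2}$ at time $T$, and it is a neck pinch modelled on a unit neck $\Psi$-close to $N$.
\end{enumerate}
\end{thm}

\begin{proof}
By (P), the flow consists of two graphs of slope at most $\Psi$ in $B_{7/8}\setminus B_{1/8}$.
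The maximum principle gives $|\theta| \le \Psi$ in $B_{7/8}$.

We first prove (2), assuming that the slices before time $t_1$ have $\epsilon_0$-necks.
Take a sequence with $\epsilon \to 0$, rescale as in (2), and normalize $\beta$ to vanish at a point of the initial neck.
By \eqref{slow}, the rescaled sizes tend to $0$ uniformly.
By Lemma \ref{lem fill}, a subsequence of the rescaled $\hat u_\pm$ converges locally uniformly.
The limit vanishes initially. Its time derivative vanishes almost everywhere, because $\partial_t u = \theta \to 0$.
So the limit is zero, and the rescaled centers tend to $0$. This gives (2).

For (1), by continuity it suffices to show that $L_{t_1}$ has a $\Psi$-neck whenever the earlier slices have $\epsilon_0$-necks.
Again take a sequence with $\epsilon \to 0$.
For any $\eta > 0$, (P) gives $|D^2u_\pm| \le \eta$ outside the ball of radius $C(\eta)(\lambda_0 + \sqrt{t_1})$ about $\xi_0$.
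If $t_1/\lambda_0^2$ stays bounded, then by (P) the flows rescaled by $\lambda_0^{-1}$ converge in $C^1$ to the static neck $N$, and we are done.
Otherwise rescale as in (2).
Proposition \ref{prop improve} handles $B_{1/2}$. On the remaining bounded annulus the potentials tend to zero, so \eqref{interior} applies.

In (3), $\lambda(t) \to 0$, so $\lambda_0^2 \le \Psi T$ by \eqref{slow}.
By (2) we may suppose that Assumption \ref{assumption} holds with $\lambda(0) = 0$. Let $x_0=\xi(0)$.
Proposition \ref{prop improve}, \eqref{decay} and \eqref{excess} show that, as $r \to 0$, the dilations by $1/r$ about $(x_0, 0)$ converge smoothly away from the time axis to a fixed static pair of planes.
These planes are $\Psi$-close to $\Pi_\pm$. They have the same phase $\theta_0$, because $\delta_k \to 0$.
So they are the planes of a unit neck $N'$.

Next, $\theta \to \theta_0$ at $(x_0,0)$, also on the neck.
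Indeed, $e^{-t/r^2}(2 - |z - x_0|^2/r^2)$ is a supersolution of the heat equation on the flow in $B_r(x_0)$.
Use it as a barrier on $[-\ell r^2, 0)$, and let $r \to 0$ and then $\ell \to \infty$.

Hence, in a chart adapted to $x_0$ and $N'$, Assumption \ref{assumption} holds with arbitrarily small $\epsilon$ on $B_r \times [t - 2r^2, t]$, for small $r$ and all $t$ close to $0$.
Proposition \ref{prop improve} now shows that $(x_0, 0)$ is a neck pinch modelled on $N'$.
\end{proof}

\subsection{Proof of Theorem \ref{main 2}}

Translate so that $T = 0$.
By \eqref{slow} and Theorem \ref{thm persistence}, suitable dilations of the flow satisfy Assumption \ref{assumption} with $\epsilon$ as small as we like and $\lambda(0) = 0$.
Then $\alpha_k \le \Psi$, so Lemma \ref{lem response} holds for all $k$ with $\eta = \Psi$.
The size from Definition \ref{defn pinch} agrees with that of Lemma \ref{lem static} up to a factor $1 + O(\Psi)$, and $\kappa(N_t) = \kappa(N) + O(\Psi)$.

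Fix a small $\eta_0 > 0$. Call an index $k \ge 2$ \emph{good} if
\begin{equation} \label{good}
2^{k/2}\alpha_k \ge 2^{j/2}\alpha_j \quad \text{for all } j \le k, \qquad \text{and} \qquad \epsilon 2^{-k} \le \eta_0\alpha_k.
\end{equation}

\begin{lem} \label{lem good}
If a neck pinch satisfies Assumption \ref{assumption} and has a good index, then it is nondegenerate.
It is also nondegenerate if $\lambda(t)^2/|t|^{5/4}$ is unbounded.
\end{lem}

\begin{proof}
If $k$ is good, then $E_k \le \epsilon 2^{-k} + \Psi\alpha_k$ and $\alpha_{k-1} \le \sqrt2\alpha_k$.
Evaluate \eqref{affine} at $t = 0$ to bound $f_{k-1}(0)$. This gives
\begin{equation} \label{linear}
\big|\lambda(t)^2 - \delta_{k-1}|t|\big| \le C\big(\epsilon 2^{-k} + \Psi\alpha_k\big)r_k^2 \quad \text{on } [s_k, 0].
\end{equation}
For small $\eta_0$ it follows that $\delta_{k-1} > 0$ and $\alpha_{k+1} \ge \frac34\alpha_k$.
So $k+1$ is good. By induction all later indices are good, $2^{-k}/\alpha_k \to 0$, and $2^{k/2}\alpha_k \to \infty$.
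In particular, $\lambda^2/|t|^{5/4}$ is unbounded.

Conversely, suppose $\lambda^2/|t|^{5/4}$ is unbounded.
Then, for any dilation satisfying Assumption \ref{assumption}, every large index at which $2^{k/2}\alpha_k$ sets a new record is good.
For large $k$, \eqref{linear} gives $\lambda(t)^2 = (1 + O(\Psi))\delta_k|t|$ on $[s_k, s_{k+1}]$, and \eqref{gap} becomes
$$\delta_{k+1} = \delta_k - (1 + O(\Psi))\,\frac{n\kappa(N)\log 4}{(4\pi)^{n/2}}\,\delta_k^{n/2}.$$
Therefore, for large $k$,
$$\delta_k^{1 - n/2} = (1 + O(\Psi))\,\frac{n(n-2)\kappa(N)}{2(4\pi)^{n/2}}\,|\log|s_k||.$$
Since $\epsilon$ can be taken arbitrarily small, \eqref{log law} follows.
\end{proof}

\emph{The degenerate cases.}
Suppose $\lambda^2 = O(|t|^\nu)$ for some $\nu > 1$.
Choose a non-integer $\nu'$ with $\frac54 \le \frac{\nu' - 1}{\nu - 1} \le \frac m2$.
By \eqref{action diff}, $|\partial_t^i(f_{k+1} - f_k)| \le C_i|s_k|^{\nu' - i}$ on $[s_{k+2}, 0]$.
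So the derivatives $f_k^{(i)}(0)$ with $i < \nu'$ converge.
By Taylor's theorem there is a polynomial $Q$ of degree less than $\nu'$ with $|f_k - Q| \le C|s_k|^{\nu'}$ on $[s_{k+1}, 0]$.
Lemma \ref{lem action} gives
$$|\lambda(t)^2 - Q(t)| \le \Psi\Lambda(s_k)^2 + C|s_k|^{\nu'} \quad \text{on } [s_{k+1}, 0].$$
Take $\epsilon$ small depending on $\nu'$ and iterate this inequality.
If $Q = 0$, we get $\lambda^2 = O(|t|^{\nu'})$.
Otherwise let $c|t|^K$ be the lowest order term of $Q$.
We get $\limsup \Lambda(s_k)^2/|s_k|^K \le 2|c|$, and then $\lambda^2 = (1 + O(\Psi))c|t|^K$ for small $|t|$.
Here $c > 0$ and $K \ge \nu > 1$. Since $\epsilon$ is arbitrary, (b) holds.

If (a) fails, Lemma \ref{lem good} lets us start with $\nu = \frac54$.
Repeating the step above, we either reach (b) or obtain (c).

\emph{The mean curvature.}
In case (a), consider the points with $d$ comparable to $r_k$ at time $s_{k+1}$.
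By \eqref{decay} and \eqref{excess}, the phases of the two sheets there differ by at least $\delta_k/2$.
These points are joined in $L_t$ by a path of length $Cr_k$.
So $\sup|H| \ge c\delta_k/r_k \to \infty$.

In case (b), $\alpha_j \le Cr_j^2$.
Summing \eqref{decay} shows that the derivatives of $v^k$ of parabolic order at most $4$ are bounded on $[s_{k+1}, 0]$, uniformly in $k$.
Let $\Lambda = \Lambda(s_k) \le Cr_k^2$. On $[s_{k+1}, s_{k+4}]$, $\lambda$ is comparable to $\Lambda$.
Since $|f_k| \le C\Lambda^2$ and $|f_k''| \le C$, the phase gap of $v^k$ is $O(\Lambda)$.

Extend $\partial_t v^k_\pm$ by projection to $\Pi_\pm$.
Join the two extensions with a cutoff at scale $\Lambda$ that is centered at the double point of $v^k$.
This gives a function $\vartheta$ on $L_t \cap B_{1/4}$ whose first derivatives in space and time are bounded.
The phase of $v^k$ solves the heat equation on its graph, so \eqref{decay} gives
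$$|\theta - \vartheta| \le C(\Lambda/d)^m, \qquad |(\partial_t - \Delta)(\theta - \vartheta)| \le C\Lambda^{-1}(\Lambda/d)^m.$$
The integral of $(\Lambda/d)^m$ over $L_t$ against any Gaussian of width $\rho$ is at most $C\min\{1, (\Lambda/\rho)^m\}$.
Apply Huisken's monotonicity formula \cite{Hui90} with weight $|\theta - \vartheta|$, using a fixed cutoff and an isometric embedding of the chart.
For $t \in [s_{k+2}, s_{k+4}]$ it yields, in $B_{1/8}$,
$$|\theta - \vartheta| \le C(\Lambda/r_k)^m + C\Lambda \le C\Lambda.$$
Thus $\theta$ oscillates by at most $C\Lambda$ on parabolic balls of radius $\Lambda$, where also $|A| \le C/\Lambda$.
The interior gradient estimate gives $|H| = |\nabla\theta| \le C$ on $[s_{k+3}, s_{k+4}]$. This proves Theorem \ref{main 2}. \qed

\section{Stable Neck Pinches} \label{sect stable}

\subsection{Stability}

\begin{prop} \label{prop stable}
Suppose $(L_t)_{t<0}$ has a nondegenerate neck pinch at the origin of a chart at time $0$.
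Let $(L^i_t)_{t<T_i}$ be flows in charts whose structures converge smoothly to the given one, with $\liminf T_i \ge 0$.
Suppose $L^i_t \to L_t$ smoothly on compact subsets of $\{t<0\}$.
Then $T_i \to 0$.
Moreover, there is a ball about the origin in which, for large $i$, $L^i$ either has bounded curvature or has exactly one singular point at time $T_i$, which is a nondegenerate neck pinch.
\end{prop}

\begin{proof}
Apply Theorem \ref{thm persistence} to $L^i$, starting from a fixed time shortly before $0$.
After a fixed dilation, $L^i$ satisfies Assumption \ref{assumption} with any final time $t_1 \le T_i$ close to $0$, for large $i$.
On compact intervals of negative times its size satisfies $\lambda_i = (1 + O(\Psi))\lambda$.

Fix a small $\rho$, let $a = \lambda(-\rho^2)^2/\rho^2$, and suppose $T_i > \rho^2$ for a large $i$.
Let $t_1 \in (-\rho^2, \rho^2]$ be maximal such that $\lambda_i^2 \le 2a\rho^2$ on $[-\rho^2, t_1)$.
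Use Section \ref{sect comparison} with final time $t_1$, and choose $k$ with $10\rho^2 \le r_k^2 < 40\rho^2$.
By \eqref{log law}, for small $\rho$ we have $\alpha_j \le C2^{(k-j)/2}a$ for $j \le k$, and $2^{-k} \le a$.
Hence $E_k \le \Psi a$.
By \eqref{affine}, $\lambda_i^2$ is within $\Psi a\rho^2$ of an affine function on $[-4\rho^2, t_1]$.
By \eqref{log law}, it is within $\Psi a\rho^2$ of $-at$ on $[-4\rho^2, -\rho^2]$.
So $|\lambda_i^2 + at| \le \Psi a\rho^2$ on $[-\rho^2, t_1]$.
This forces $t_1 = \rho^2$ and then $\lambda_i(t_1)^2 < 0$, which is absurd. Thus $T_i \to 0$.

Now suppose $L^i$ is singular at time $T_i$. The singularity is a neck pinch by Theorem \ref{thm persistence}.
Take $T_i$ as the final time.
For each fixed $j$ and large $i$, \eqref{slow} shows that $\alpha_j$ agrees with the corresponding number for $L$ up to a factor $1 + O(\Psi)$.
By \eqref{log law}, a large fixed index $k$ is then good. Lemma \ref{lem good} completes the proof.
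\end{proof}

\subsection{A Model Flow in $\C^n$}

Normalize \eqref{neck expansion} so that $q_+ = 0$ and $q_- = 1$.
For large $R$, put $\delta = n\arctan R^{-n}$ and
$$\bar v_+ = \tfrac12R^{-n}|x|^2 + \delta t, \qquad \bar v_- = 1.$$
This is an exact immersed flow, with double point $0$ and action $1 - \delta t$.
Let $L^R$ be obtained from $N$ by interpolating its potentials to $\bar v_\pm(\cdot, 0)$ on $R \le |x| \le 2R$.
Then $|u_\pm - \bar v_\pm| \le C|x|^{2-n}$ and $|\theta| \le C\delta$, with $C$ independent of $R$.

\begin{prop} \label{prop model}
For large $R$, the bounded curvature flow starting from $L^R$ becomes singular in finite time at exactly one point, which is a nondegenerate neck pinch.
\end{prop}

\begin{proof}
Here $\Psi \to 0$ as $R \to \infty$.
Let $T$ be the maximal time. The maximum principle gives $|\theta| \le C\delta$.
Theorem \ref{thm persistence} applies on arbitrarily large balls, so all slices have $\Psi$-necks.
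Fill in the sheets on $\R^n \times [0,T)$, and let $w = \hat u - \bar v$ and $\Lambda = \sup_{[0,t]}\lambda$.

Argue as in Lemma \ref{lem decay}, with $F = F_0$, and add the stationary barrier to account for the initial data. This gives
$$|w| \le C(1 + |x|)^{2-m} + C\Lambda^m(\Lambda + d)^{2-m}.$$
In particular $|w| \le C\Lambda^2$, so $|Dw| \le C\Lambda$ and $|\xi(t)| \le C\Lambda$.
Therefore $|w| \le C\Lambda^m(\Lambda + d)^{2-m}$.
The proof of Lemma \ref{lem action}, with $\bar v$ in place of $v^s$, gives
$$|\lambda(t)^2 - (1 - \delta t)| \le \Psi\Lambda^2.$$
Hence $\Lambda^2 \le 2$ and $T < \infty$.
By Theorem \ref{thm persistence} there is one singular point, and it is a neck pinch.
Since $\lambda \to 0$, we have $\lambda^2 = \delta(T-t) + O(\Psi)$.

Dilate about $(0,T)$ by $\sqrt{2/T}$.
Then Assumption \ref{assumption} holds with $\epsilon = C\delta$, and $\alpha_k = \delta(1 + O(4^k\Psi))$.
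Fix $k$ with $C2^{-k} \le \eta_0/2$. This index is good for large $R$, and Lemma \ref{lem good} applies.
\end{proof}

\subsection{Proof of Theorem \ref{main 1}}

\emph{Existence.}
Choose an $\epsilon$-flat chart at the double point in which $J$ is standard at the origin and $\hat L = \Pi_+ \cup \Pi_-$.
Fix a large $R$.
Replace $\hat L$ in this chart by $\ell L^R$ with $\ell$ small, cutting off the potential $\frac12R^{-n}|x|^2$ between the radii $\frac14$ and $\frac12$.
The result is a closed graded Lagrangian.

Dilate its flow by $1/\ell$ and let $\ell \to 0$.
The initial data have uniformly bounded curvature and converge smoothly to $L^R$.
Let $T$ be the singular time of the model flow.
By (P), applied to each local sheet, the curvature stays bounded outside a fixed ball up to time $2T$.
By uniqueness of flows with bounded curvature \cite{CY07}, the flows converge smoothly to the model flow on $[0,T)$.
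Using (P) again, their curvature stays bounded outside any neighborhood of the pinch point until slightly after time $T$.
By Proposition \ref{prop stable}, for small $\ell$ the flow has exactly one singular point at its first singular time, and this is a nondegenerate neck pinch.

\emph{Openness.}
The same argument applies to any sequence of initial data that converges smoothly to a Lagrangian with the stated property.

\emph{Continuation.}
By Proposition \ref{prop improve} and \eqref{hessian}, $D^2u_\pm(\cdot, T)$ extends continuously across the singular point.
So $L_T$ is a $C^1$ immersed Lagrangian, and its tangent planes at that point are the planes of a Lawlor neck.
Mollify the two potentials near this point and flow the resulting smooth immersed Lagrangians.
By (P), these flows exist for a uniform time with uniform estimates.
A subsequential limit is a smooth immersed graded flow for $t > T$ that converges to $L_T$ in $C^1$ as $t \searrow T$. \qed

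\section{Closed Flows Pinch to Finite Order} \label{sect finite order}

Suppose Theorem \ref{main 3} is false, and normalize so that Assumption \ref{assumption} holds with $T=0$. Put
$$p = \tfrac75, \qquad \mm(r) = \Lambda(-r)^2.$$
Then $\mm(r) > 0$ for $r > 0$, and $\mm(r) = O(r^j)$ for every $j$.
By \eqref{decay}, the derivatives of $v^k$ on $[s_{k+1},0]$ are bounded uniformly in $k$, and $v^k(\cdot,0)$ converges smoothly.
So $L_0$ is the image of a smooth immersion $\iota$ of a closed manifold, with $\iota(o_+) = \iota(o_-) = x_0$.
We will use that closed immersed flows are holomorphic in time.

\subsection{Complex Time}

We choose a parametrization in which the double point does not move.
Let $Y$ be a normal field along $\iota$.
By transversality, there are unique tangent vectors $V_\pm$ at $o_\pm$ with $Y(o_+) + V_+ = Y(o_-) + V_-$.
Extend them linearly to a smooth tangent field $\mathcal VY$, and put $\iota_Y = \exp_\iota(Y + \mathcal VY)$.
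Then $\iota_Y(o_+) = \iota_Y(o_-)$, and every immersed submanifold $C^1$-close to $L_0$ is the image of a unique $\iota_Y$.

Let $\mathcal E$ be the closure of the smooth normal fields in $C^{2,1/2}$.
Mean curvature flow takes the form $\dot Y = \mathcal F(Y)$.
The Calabi--Yau metric is real analytic, so $\mathcal F$ is an analytic map from a neighborhood of $0$ in $\mathcal E$ to $C^{0,1/2}$.
Its linearization at $0$ is the normal Laplacian plus terms of lower order.
The phase gap $\delta(Y)$ is an analytic function of the $1$-jets of $\iota_Y$ at $o_\pm$.

Let $\epsilon_1 = \epsilon_1(p)$ be as in Lemma \ref{lem complex}.
For $\zeta \in \C$ with $|\zeta| \le 1$ and $\operatorname{Re}\zeta > 0$, the equation $\dot Y = \zeta\mathcal F(Y)$ is parabolic, and its solutions depend holomorphically on $\zeta$; see \cite{Ang90} and \cite[Ch.~8]{Lun95}.
Hence there is $r_*>0$ such that the solution $\mathcal S_tY$, for $Y$ near $0$ in $\mathcal E$, extends holomorphically to
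$$\Sigma = \{z = x + iy : x > \epsilon_1|y|,\ |z| < r_*\}.$$
The extension is uniformly Lipschitz in $Y$, and $\delta(\mathcal S_zY)$ is bounded.
Lipschitz dependence also shows that a smooth family with $\|\dot Y - \mathcal F(Y)\|_{\mathcal E} \le e$ satisfies
\begin{equation} \label{shadow}
\|Y(t) - \mathcal S_{t-s}Y(s)\|_{\mathcal E} \le Ce.
\end{equation}

\subsection{Proof of Theorem \ref{main 3}}

Fix a large $k$. For $l \ge 0$ define
$$b_l = 2^{-l}\mm(4^{1-k}), \quad \tau_l = b_l^{1/(40(n+12))}, \quad R_0 = 4^{-k}, \quad R_{l+1} = (1 - 2\sqrt{\tau_l})R_l.$$
For large $k$ we have $R_l \ge R_0/2$ for all $l$.
We prove by induction that $\mm(R_l) \le b_l$.
This gives $\mm(R_0/2) = 0$, a contradiction.

Assume the bound holds up to the index $l$. Write $\tau = \tau_l$ and
$$\rho_i = (1+\tau)^{-i/10}R_l, \qquad v^{(i)} = v^{-\rho_i}, \qquad f_{(i)} = f_{-\rho_i}, \qquad e_i = (\tau\rho_i)^2\mm(\rho_i)^p.$$
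Since $\mm$ vanishes to infinite order and $\mm(\rho_i) \le b_l$, for large $k$ we have
\begin{equation} \label{absorb}
\mm(\rho_i)^{1/20} \le (\tau\rho_i)^{n+12}.
\end{equation}
All constants below are independent of $k$, $l$ and $i$.

\emph{Step 1: holomorphic functions.}
We have $\frac m2 - p \ge \frac1{20}$.
By \eqref{decay} and \eqref{absorb}, the derivatives of $v^{(i+1)} - v^{(i)}$ of parabolic order at most $20$ are bounded by $Ce_i$ for $t \ge -\rho_{i+2}$.
The same bound holds for $u - v^{(i)}$ on $\{\frac18 \le |x| \le \frac14\}$.

Similarly, for $t \ge -\rho_1$, these derivatives of $v^{-R_j} - v^{-R_{j-1}}$ are bounded by $Cb_j$ for $0 \le j \le l$, where $R_{-1} = 4R_0$.
Summing, we see that $v^{(i)}$ is uniformly bounded in this norm on $[-\rho_{i+1}, 0]$.
It is also $C^0$-close to $\hat u(\cdot, 0)$ when $k$ is large.

Glue $v^{(i)}$ to $L_t$ across the annulus.
This gives closed immersed submanifolds $\iota_{Y_i(t)}$ for $t \in [-\rho_{i+1}, 0]$, with $Y_i$ small in $\mathcal E$ and
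$$\|\dot Y_i - \mathcal F(Y_i)\|_{\mathcal E} \le Ce_i, \qquad \|Y_{i+1} - Y_i\|_{\mathcal E} \le Ce_i \quad (t \ge -\rho_{i+2}).$$
Put $\nu(x+iy) = |x| + \epsilon_1|y|$.
The function
$$g_i(z) = \delta\big(\mathcal S_{z + \rho_{i+1}}Y_i(-\rho_{i+1})\big)$$
is bounded and holomorphic on $\{\nu < \rho_{i+1}\}$. By \eqref{shadow} and \eqref{action evol},
\begin{equation} \label{g}
|g_{i+1} - g_i| \le Ce_i \ \text{ on } \{\nu < \rho_{i+2}\}, \qquad |g_i + f_{(i)}'| \le Ce_i \ \text{ on } (-\rho_{i+1}, 0].
\end{equation}

Take a partition of unity $\zeta_i$ on $(0, \rho_3]$ with $\zeta_i$ supported in $(\rho_{i+4}, \rho_{i+2})$ and $|\zeta_i'| \le C/(\tau\rho_i)$.
Set $\varphi = \sum_i\zeta_i(\nu)g_i$.
Then $\varphi$ is bounded, and \eqref{g} gives
\begin{equation} \label{dbar}
|\bar\partial\varphi| \le C\,\mm((1+\tau)\nu)^p.
\end{equation}
On $[-\rho_{i+1},0]$ we have $|f_{(i)}| \le 2\mm(\rho_i)$ and $|f_{(i)}''| \le C$, so $|f_{(i)}'| \le C\mm(\rho_i)^{1/2}$.
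Hence $\varphi(-r) = O(r^j)$ for every $j$.

\emph{Step 2: $\varphi$ controls the neck.}
Let $\ell = \lceil\log_2(1/\mm(\rho_i))\rceil$ and $h = (\rho_{i+2} - \rho_{i+3})/\ell$.
Apply Lemma \ref{lem action} with $s = t - h$, and compare $f_{t-h}$ with $f_{(i)}$ by \eqref{action diff} and \eqref{absorb}.
For $t \ge -\rho_{i+2}$ this gives
$$\Lambda(t)^2 \le \sup_{[-\rho_{i+2}, 0]}|f_{(i)}| + C\mm(\rho_i)^p + \tfrac12\Lambda(t-h)^2.$$
Iterating $\ell$ times from $t = -\rho_{i+3}$, we obtain
$$\mm(\rho_{i+3}) \le 2\sup_{[-\rho_{i+2},0]}|f_{(i)}| + C\mm(\rho_i)^p.$$
Since $f_{(j)}(0) \to 0$, we have $|f_{(i)}(0)| \le C\sum_{j \ge i}e_j \le C\mm(\rho_i)^p$.
For $i \ge 1$, \eqref{g} gives $|f_{(i)}' + \varphi| \le C\mm(\rho_{i-1})^p$ on $[-\rho_{i+2}, 0)$.
Therefore, for $r \le R_l/(1+\tau)^2$,
\begin{equation} \label{observe}
\mm(r) \le Cr\sup_{0 < r' \le (1+\tau)r}|\varphi(-r')| + C\,\mm((1+\tau)r)^p.
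\end{equation}

By \eqref{dbar}, \eqref{observe} and Lemma \ref{lem complex}, $\mm(R_{l+1}) \le e^{-1/\tau_l} \le b_{l+1}$.
This completes the induction. \qed

\appendix

\section{A Lemma on Almost Holomorphic Functions} \label{appendix}

The first step of the following proof is a variant of the Hartman--Wintner argument \cite{HW53}, and the second is of Phragm\'en--Lindel\"of type.

\begin{lem} \label{lem complex}
For $p > 1$ there is $\epsilon_1 > 0$, and for $C_2 \ge 1$ there is $c > 0$, with the following property.
Let $0 < r_0, \tau \le c$, $\gamma = 1 + \tau$, and $\nu(x+iy) = |x| + \epsilon_1|y|$.
Let $\mm : (0, r_0] \to [0,c]$ be nondecreasing.
Let $\varphi$ be locally Lipschitz on $\{0 < \nu \le r_0/\gamma\}$ with $|\varphi| \le C_2$.
Suppose that $\mm(r)$ and $\varphi(-r)$ are $O(r^j)$ for every $j$, that $|\bar\partial\varphi| \le C_2\mm(\gamma\nu)^p$, and that
\begin{equation} \label{obs}
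\mm(r) \le C_2r\sup_{0 < r' \le \gamma r}|\varphi(-r')| + C_2\mm(\gamma r)^p \quad \text{for } r \le r_0/\gamma^2.
\end{equation}
Then $\mm((1 - 2\sqrt\tau)r_0) \le e^{-1/\tau}$.
\end{lem}

\begin{proof}
Let $G$ be bounded and locally Lipschitz on a domain $D \subset B_1$.
Subtracting the Cauchy transform of $\bar\partial G$ shows that
\begin{equation} \label{max}
\sup_D|G| \le \sup_{\partial D\setminus\{0\}}|G| + C\sup_D|\bar\partial G|.
\end{equation}

\emph{Step 1: $\mm(r) + \sup_{|z| = r}|\varphi| = O(e^{-r^{-3}})$.}
Suppose $z^{-j}\varphi$ is bounded.
Its $\bar\partial$-derivative is bounded, so it is H\"older continuous at $0$. It vanishes at $0$, as we see along the negative axis.
Then $z^{-j-1}\varphi$ has a removable singularity and is bounded.
By induction, $z^{-j}\varphi$ is bounded for every integer $j$.

For real $j > 0$ let $\mu(j) = \sup_r\mm(r)^{1/j}/r$. This is finite and nondecreasing in $j$.
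Put $\gamma_1 = \gamma(1 + \epsilon_1)$, so that $\gamma\nu(z) \le \gamma_1|z|$.
For integers $j$, \eqref{max} applied to $z^{-j}\varphi$ on a disc gives
\begin{equation} \label{power}
|\varphi(z)| \le C\big(A^j + \gamma_1^j\mu(j/p)^j\big)|z|^j,
\end{equation}
where $A$ depends on $r_0$.
With \eqref{obs}, this gives $\mu(j) \le C^{1/j}\max\{A, \gamma_1^2\mu(j/p)\}$, after increasing $A$.
So $\mu(j) \le \max\{2A, \gamma_1^3\mu(j/\sqrt p)\}$ for all large real $j$.
Choose $\epsilon_1$ and $c$ so that $\gamma_1^3 \le p^{1/8}$. Then $\mu(j) = O(j^{1/4})$.
Taking $j$ to be a small multiple of $r^{-4}$, in the definition of $\mu$ and in \eqref{power}, proves the claim.

\emph{Step 2.}
Let $r_1 = r_0/\gamma^2$, $\zeta = -r_1/z - 1$, and $\psi(r) = (r_1/r - 1)_+^2$.
The domain $D = \{|\arg\zeta| < \pi/4\}$ is a lens with vertices $-r_1$ and $0$.
On $D$ we have $|y| \le \min\{|x|, r_1 - |x|\}$, and therefore
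$$\operatorname{Re}\zeta^2 \le \psi(|x|) \le \Big(\frac{1 + \epsilon_1}{1 - \epsilon_1}\Big)^2\psi(\nu).$$
Also $\sqrt{\psi(r)} \le \gamma\sqrt{\psi(\gamma r)} + \tau$.
For small $\epsilon_1$ and $\tau$ it follows that
\begin{equation} \label{weights}
\psi(r) \le \sqrt p\,\psi(\gamma r) + C\tau^2, \qquad \operatorname{Re}\zeta^2 \le \sqrt p\,\psi(\gamma\nu) + C\tau^2.
\end{equation}

For $0 \le j \le \tau^{-2}$, set $Q(j) = \sup_r\mm(r)e^{j\psi(r)}$.
By Step 1, $Q$ is finite and continuous, and $G = \varphi\,e^{\sqrt p\,j\zeta^2}$ is bounded on $D$.
We have $|G| \le C_2$ on $\partial D \setminus \{0\}$, and \eqref{weights} gives $|\bar\partial G| \le CQ(j)^p$.
By \eqref{max},
$$|\varphi(-r)| \le C\big(1 + Q(j)^p\big)e^{-\sqrt p\,j\psi(r)}.$$
Insert this into \eqref{obs} and use \eqref{weights} again. We get
$$Q(j) \le \mm(r_0) + Cr_0 + CQ(j)^p,$$
where $C$ depends only on $p$ and $C_2$.
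Since $Q(0) \le c$, continuity gives $Q(\tau^{-2}) \le 1$ when $c$ is small.
At $r = r_1/(1 + \sqrt\tau) \ge (1 - 2\sqrt\tau)r_0$ we have $\psi(r) = \tau$. Hence $\mm(r) \le e^{-1/\tau}$.
\end{proof}

\begin{thebibliography}{STW24}

\bibitem[Ang90]{Ang90} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990).

\bibitem[CL03]{CL03} L. Caffarelli and Y. Y. Li, \emph{An extension to a theorem of J\"orgens, Calabi, and Pogorelov}, Comm. Pure Appl. Math. \textbf{56} (2003).

\bibitem[CY07]{CY07} B.-L. Chen and L. Yin, \emph{Uniqueness and pseudolocality theorems of the mean curvature flow}, Comm. Anal. Geom. \textbf{15} (2007).

\bibitem[Gho26]{Gho26} S. Ghosh, \emph{Fredholm theorems for parabolic operators over a b-fibration}, arXiv:2611.36262.

\bibitem[HW53]{HW53} P. Hartman and A. Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. \textbf{75} (1953).

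\bibitem[HV97]{HV97} M. A. Herrero and J. J. L. Vel\'azquez, \emph{On the melting of ice balls}, SIAM J. Math. Anal. \textbf{28} (1997).

\bibitem[Hui90]{Hui90} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. \textbf{31} (1990).

\bibitem[INS19]{INS19} T. Ilmanen, A. Neves, and F. Schulze, \emph{On short time existence for the planar network flow}, J. Differential Geom. \textbf{111} (2019).

\bibitem[IJS16]{IJS16} Y. Imagi, D. Joyce, and J. Oliveira dos Santos, \emph{Uniqueness results for special Lagrangians and Lagrangian mean curvature flow expanders in $\C^m$}, Duke Math. J. \textbf{165} (2016).

\bibitem[Joy15]{Joy15} D. Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. \textbf{2} (2015).

\bibitem[Law89]{Law89} G. Lawlor, \emph{The angle criterion}, Invent. Math. \textbf{95} (1989).

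\bibitem[LS24]{LS24} Y. Li and G. Sz\'ekelyhidi, \emph{Singularity formations in Lagrangian mean curvature flow}, preprint, 2024.

\bibitem[LSS22]{LSS22} J. Lotay, F. Schulze, and G. Sz\'ekelyhidi, \emph{Neck pinches along the Lagrangian mean curvature flow of surfaces}, preprint, 2022.

\bibitem[Lun95]{Lun95} A. Lunardi, \emph{Analytic semigroups and optimal regularity in parabolic problems}, Birkh\"auser, 1995.

\bibitem[Nev07]{Nev07} A. Neves, \emph{Singularities of Lagrangian mean curvature flow: zero-Maslov class case}, Invent. Math. \textbf{168} (2007).

\bibitem[Nev13]{Nev13} A. Neves, \emph{Finite time singularities for Lagrangian mean curvature flow}, Ann. of Math. \textbf{177} (2013).

\bibitem[Sto23]{Sto23} M. Stolarski, \emph{On the structure of singularities of weak mean curvature flows with mean curvature bounds}, arXiv:2311.16262.

\bibitem[SS26a]{SS26a} M. Stolarski and W.-B. Su, \emph{Finite-time singularities of Lagrangian mean curvature flow with quantitatively precise dynamics}, arXiv:2607.03152.

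\bibitem[SS26b]{SS26b} M. Stolarski and W.-B. Su, \emph{Existence of Lagrangian mean curvature flow singularities with bounded mean curvature}, arXiv:2611.06248.

\bibitem[STW24]{STW24} W.-B. Su, C.-J. Tsai, and A. Wood, \emph{Infinite-time singularities of the Lagrangian mean curvature flow}, arXiv:2401.02228.

\bibitem[Sz\'e26]{Sze26} G. Sz\'ekelyhidi, \emph{Generic neck pinch singularities along 2D Lagrangian mean curvature flow}, arXiv:2602.15771.

\bibitem[TY02]{TY02} R. P. Thomas and S.-T. Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. \textbf{10} (2002).

\bibitem[Whi05]{Whi05} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. \textbf{161} (2005).

\bibitem[Woo24]{Woo24} A. Wood, \emph{Singularities of equivariant Lagrangian mean curvature flow}, Comm. Anal. Geom. \textbf{32} (2024).

\end{thebibliography}

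\end{document}
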